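# Exact controllability for the gravity water wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact controllability of periodic water waves without surface tension, in any dimension and at any depth. The control is a pressure applied on an arbitrary open part of the free surface. The equation linearized at rest is not exactly controllable in any finite time, because the group velocity of short waves tends to zero. We prove that the nonlinear equation is nevertheless locally exactly controllable near rest in finite time. The relevant geometrical condition is that every fluid particle of the surface passes through the control region, and we realize it by means of the Stokes drift. In one horizontal dimension we then prove a global result along connected families of travelling waves. In particular, every smooth wave of the Stokes branch, however close to the highest wave, can be generated from rest, and absorbed, exactly and in finite time.

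**AMS subject classifications.** 93B05, 93C20, 76B15, 76B75, 35Q35

## 1. Introduction and main results

Let $d\ge1$, $g>0$ and $0<h\le\infty$, and let $\omega$ be a nonempty open subset of $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The control system studied in this paper is
$$
\begin{cases}
\eta_t=G(\eta)\psi,\\[2pt]
\psi_t+g\eta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\eta|^2)B^2=P,\qquad \operatorname{supp}P(t,\cdot)\subset\omega .
\end{cases}\tag{1.1}
$$
The fluid occupies $\{-h<y<\eta(t,x)\}$. Its velocity potential $\phi$ is the harmonic function of finite energy with $\phi=\psi$ on the surface and, if $h<\infty$, with $\phi_y=0$ on the bottom. The Dirichlet–Neumann operator is $G(\eta)\psi=(\phi_y-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$, and $-P$ is the applied pressure. The vertical velocity, the horizontal velocity and the Taylor coefficient on the surface are
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad a=g+B_t+V\cdot\nabla B. \tag{1.2}
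$$
We set $u=(\eta,\psi)$ and write (1.1) as $u_t=F(u)+(0,P)$.

The mean of $\eta$ is conserved. We take as state space the Fréchet space
$$
X=\Big\{(\eta,\psi)\in C^\infty(\mathbb T^d)^2:\ \int\eta\,dx=0\Big\},\qquad \|u\|_n=\|\eta\|_{H^n}+\|\psi\|_{H^{n+1/2}},
$$
and denote by $X^n$ its completion for $\|\cdot\|_n$. A *trajectory* on $[0,T]$ is a smooth solution $(u,P)$ of (1.1) with $u(t)\in X$, $\eta>-h$, $a>0$ and $P\in C_c^\infty((0,T)\times\omega)$. We say that it *steers* $u(0)$ to $u(T)$. Trajectories can be concatenated, since the controls vanish near the end times.

When surface tension is added to (1.1), local exact controllability was proved by Alazard, Baldi and Han-Kwan [3] for $d=1$, and by Zhu [24] in higher dimension under the geometric control condition. Haus and Pasquali [13] added variable bottoms and constant vorticity, and Wan and Yang [21] treated hydroelastic waves. In all these models short waves travel fast, and the equation linearized at rest is controllable.

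For pure gravity waves, the known results concern linear control in infinite time (Reid and Russell [17]), observability and decay estimates for the energy (Alazard [1, 2]), and polynomial decay for linear damped models (Alazard, Marzuola and Wang [4]). To our knowledge the exact controllability of (1.1) has remained open, even for $d=1$. The difficulty is that waves of frequency $k$ have a group velocity of order $|k|^{-1/2}$. We record its familiar consequence.

**Proposition 1.1.** *Let $\overline\omega\ne\mathbb T^d$ and $T>0$. There are states in $X$ which the linear system $\eta_t=G(0)\psi$, $\psi_t+g\eta=P$ cannot reach from rest at time $T$ by any smooth $P$ supported in $[0,T]\times\overline\omega$.*

We show that the nonlinearity removes this obstruction. The first step concerns infinite time. A *decaying trajectory* is a smooth solution on $[0,\infty)$, with $\eta>-h$ and $a>0$, such that $P$ vanishes near $t=0$ and outside a compact subset of $\omega$, and such that $u$, $P$ and all their derivatives decay faster than any power of $t$. The topology on such functions is given in (2.1).

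**Theorem 1.1.** *There is an open neighbourhood $\mathcal V_0$ of $0$ in $X$ with the following properties.*

*(i) Every $u_0\in\mathcal V_0$ is the initial state of a decaying trajectory $\mathcal T(u_0)$. The map $\mathcal T$ is smooth and $\mathcal T(0)=0$.*

*(ii) Each $\mathcal T(u_0)$ is a limit of decaying trajectories which vanish identically for large $t$.*

The particles of the surface move by the flow
$$
\partial_t\Theta(t,x)=V(t,\Theta(t,x)),\qquad \Theta(0,x)=x. \tag{1.3}
$$

**Definition.** A trajectory $(\bar u,\bar P)$ on $[0,T]$ is *sweeping* if every curve $t\mapsto\Theta(t,x)$ meets $\omega$. It is *exactly controllable* if, for every neighbourhood $\mathcal O$ of $(\bar u,\bar P)$ in $C^\infty([0,T]\times\mathbb T^d)$, every state close enough to $\bar u(0)$ is steered to every state close enough to $\bar u(T)$ by a trajectory in $\mathcal O$.

Sweeping is an open condition. For $d=1$, a *travelling wave* with profile $w\in X$ is a solution of (1.1) with $P=0$ of the form $w(x-ct)+(0,\gamma t)$, where $c,\gamma\in\mathbb R$. It is *nontrivial* if $\eta\not\equiv0$, and then $c\neq0$.

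**Theorem 1.2.** *A sweeping trajectory on $[0,T]$ is exactly controllable in each of the following cases:*

*(a) it starts from rest;*

*(b) $d=1$, it is a nontrivial travelling wave, and $T>2\pi/|c|$.*

The state of rest is not sweeping unless $\omega=\mathbb T^d$. We shall construct a sweeping trajectory which starts from rest and returns exactly to rest. This gives our main result.

**Theorem 1.3.** *Let $d\ge1$, $0<h\le\infty$, and let $\omega\subset\mathbb T^d$ be any nonempty open set. Let $N\in\mathbb N$ and $\varepsilon_0>0$. There are $T_0>0$, $s\in\mathbb N$ and $\delta>0$ such that, for all $T\ge T_0$ and all $u_0,u_1\in X$ with*
$$
\|u_0\|_s<\delta,\qquad\|u_1\|_s<\delta,
$$
*there is a trajectory $(u,P)$ on $[0,T]$ with $u(0)=u_0$, $u(T)=u_1$ and $\|(u,P)\|_{C^N([0,T]\times\mathbb T^d)}<\varepsilon_0$.*

Data of finite regularity are also allowed, with a fixed loss of derivatives (Remark 4.1). We do not estimate $T_0$.

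Travelling waves are equilibria in a moving frame. Passing from one of them to the next gives a result for large states.

**Theorem 1.4.** *Let $d=1$, and let $\mathcal W\subset X$ be a connected set of profiles of travelling waves with $0\in\mathcal W$. There is an open set $\mathcal U\supset\mathcal W$ in $X$ such that every state of $\mathcal U$ can be steered to every other one in finite time.*

The plan of the proof comes from Yao's work [23] on quasilinear wave equations. There, the controllability of the equation linearized at an equilibrium is read from a geometry determined by that equilibrium, smooth controls are produced with a cutoff, and the local results are joined along a curve of equilibria, as Schmidt [18] had done for strings. Here the particle flow (1.3) takes the place of Yao's Riemannian metric. The new difficulty is that the equilibrium of main interest fails the geometrical condition.

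The use of a loop through an uncontrollable equilibrium is Coron's return method [10]. It was applied to the shallow water tank in [9] and to vanishing characteristic speeds in [11], and Beauchard and Coron [6] combined it with the Nash–Moser theorem. In Lagrangian coordinates our control region moves; the benefit of moving controls for equations with non-propagating modes is known from [16]. The form of the linearized equation, and its treatment by the Nash–Moser theorem, are due to Lannes [15]. The drift of particles under a wave goes back to Stokes [19].

We close this section with two examples.

**Example 1.1.** Let $d=2$ and let $\omega$ be a small disc, so that the geometric control condition fails. By Theorem 1.3, a pressure acting in $\omega$ can give to water initially at rest any sufficiently small smooth shape of mean zero, with zero velocity at the final time.

**Example 1.2.** Let $d=1$ and $h=\infty$. The symmetric Stokes waves bifurcate from rest along a connected branch which approaches the wave of greatest height [7, 14]. By elliptic regularity the branch is connected in $X$. By Theorem 1.4, each of its waves can be created from rest, changed into any other, or brought to rest, by a pressure acting on an arbitrarily short interval.

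## 2. Solutions on long time intervals

We use Hamilton's terminology [12]. A map $\Phi$ between graded Fréchet spaces is *tame* if it is continuous and satisfies, near each point, $|\Phi(u)|_n\le C_n(1+|u|_{n+r})$ with $r$ independent of $n$. It is *smooth tame* if it is smooth and all its derivatives are tame. We need three results of [12], namely Theorems II.3.1.1, III.1.1.1 and III.1.1.3.

**(H1)** If a smooth tame family of invertible linear maps has a tame family of inverses, then the family of inverses is smooth tame.

**(H2)** Let $\Phi$ be a smooth tame map from an open subset of a tame space to a tame space. If $D\Phi(u)$ has a smooth tame family of inverses on that set, then $\Phi$ is locally invertible, with smooth tame inverse.

**(H3)** If $D\Phi(u)$ has only a smooth tame family of right inverses, then for each $\bar u$ the map $\Phi$ has a smooth tame right inverse defined near $\Phi(\bar u)$ and sending $\Phi(\bar u)$ to $\bar u$.

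In (H1) it suffices to check the tame estimates. Continuity then follows from the identity $L_u^{-1}-L_v^{-1}=L_u^{-1}(L_v-L_u)L_v^{-1}$.

Let $I=[0,T]$ or $I=[0,\infty)$. Let $\mathcal S(I)$ be the space of smooth functions on $I\times\mathbb T^d$ for which all the norms
$$
|f|_n=\|f\|_{C^n(I\times\mathbb T^d)}+\sup_{t,x}\,(1+t)^{n/2}|f(t,x)| \tag{2.1}
$$
are finite. On the half-line, interpolation gives
$$
\|f\|_{C^j([t,t+1]\times\mathbb T^d)}\le C_{i,j}(1+t)^{-i/2}|f|_{i+j}. \tag{2.2}
$$

The space $\mathcal S(I)$ is tame. For bounded $I$ this is in [12, §II.1.3]. On the half-line, extend $f$ across $t=0$ by a Seeley operator, multiply by $\varsigma(t-j)$, where $\varsigma\in C_c^\infty(-\pi,\pi)$ and $\sum_j\varsigma(t-j)^2=1$, and expand each piece in a Fourier series in $(t,x)$. This makes $\mathcal S(I)$ a tame direct summand of the space of sequences with norms $\sum_{j,l}(\langle j\rangle^{1/2}+\langle l\rangle)^n|c_{j,l}|$, which is tame by the same section of [12]. Here $\langle l\rangle=(1+|l|^2)^{1/2}$.

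Let $\mathcal X(I)$ be the tame space of those $u\in\mathcal S(I)^2$ with $u(t)\in X$ for all $t$.

**Convention.** We fix $\bar u\in\mathcal X(I)$. It is the state of a trajectory if $I$ is bounded, and it is $0$ if $I=[0,\infty)$. The function $u\in\mathcal X(I)$, which need not solve (1.1), ranges over a small ball around $\bar u$ for a norm $|\cdot|_r$. The integer $r$ may increase finitely many times but never depends on $n$. Constants are uniform in $u$.

**Lemma 2.1.** *Let $\eta$ range over $\{\eta\in C^3(\mathbb T^d):\min\eta>-h\}$, and let $\mu(\varphi)$ denote the mean of $\varphi$. The following hold, with locally uniform constants.*

*(i) The map $\eta\mapsto G(\eta)$ is analytic with values in $\mathcal L(H^\sigma,H^{\sigma-1})$ for $\frac12\le\sigma\le\frac32$. The operator $G(\eta)$ is symmetric, and $(G(\eta)\varphi,\varphi)+\mu(\varphi)^2$ is equivalent to $\|\varphi\|^2_{H^{1/2}}$.*

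*(ii) The map $(\eta,\theta)\mapsto[G(\eta),\theta]$, $\theta\in C^2(\mathbb T^d)$, is analytic with values in $\mathcal L(L^2)$.*

*(iii) For every vector field $Y$, $|(Y\cdot\nabla\varphi,G(\eta)\varphi)|\le C\|Y\|_{C^1}\|\varphi\|_{H^{1/2}}^2$.*

**Proof.** These facts are standard, and we recall the argument. Put $y=z+\rho(z)\eta(x)$ for $-h<z<0$. If $h<\infty$, take $\rho=1+z/h$. If $h=\infty$, take $\rho$ of bounded support with $\rho(0)=1$ and $|\rho'\eta|<1$. The Dirichlet integral becomes $\int A\nabla_{x,z}w\cdot\nabla_{x,z}w$, where $A$ is symmetric, uniformly positive, and rational in $(\eta,\nabla\eta)$. If $w=E\varphi$ is the extension of $\varphi$ of least energy, then
$$
(G(\eta)\varphi,\varphi')=\int A\nabla_{x,z}w\cdot\nabla_{x,z}w' \tag{2.3}
$$
for every extension $w'$ of $\varphi'$ of finite energy.

The Lax–Milgram lemma applies uniformly to complex $\eta$ in a $C^1$ neighbourhood of a real one. This proves (i) for $\sigma=\frac12$. Invariance under translations gives
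$$
\partial_j(G(\eta)\varphi)=G(\eta)\partial_j\varphi+DG(\eta)[\partial_j\eta]\varphi .
$$
The case $\sigma=\frac32$ follows, and the other cases follow by interpolation.

For (ii), extend $\theta$ to a function $\tilde\theta$ supported near $z=0$. The function $v=E(\theta\varphi)-\tilde\theta w$ vanishes at $z=0$ and satisfies
$$
\operatorname{div}(A\nabla v)=-2A\nabla\tilde\theta\cdot\nabla w-w\operatorname{div}(A\nabla\tilde\theta).
$$
Its $H^2$ norm near $z=0$ is therefore at most $C\|\theta\|_{C^2}\|\varphi\|_{H^{1/2}}$. Since $[G,\theta]\varphi=e_z\cdot(A\nabla v+wA\nabla\tilde\theta)|_{z=0}$, the commutator is bounded on $H^{1/2}$. It is bounded on $H^{-1/2}$ by transposition, and hence on $L^2$. The bounds are uniform for complex $\eta$ near a real one, which gives analyticity.

For (iii), take $w'=Y\cdot\nabla_xw$ in (2.3) and integrate by parts in $x$. ∎

For a derivative $\partial^\alpha$ in $(t,x)$, the function $\partial^\alpha(G(\eta)\varphi)$ is a linear combination of terms
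$$
D^jG(\eta)[\partial^{\alpha_1}\eta,\dots,\partial^{\alpha_j}\eta]\,\partial^{\alpha_0}\varphi,\qquad \alpha_0+\dots+\alpha_j=\alpha,\quad \alpha_1,\dots,\alpha_j\ne0. \tag{2.4}
$$
The $L^2$ norm of such a term is at most $C\|\partial^{\alpha_0}\varphi\|_{H^1}\prod_{i\ge1}\|\partial^{\alpha_i}\eta\|_{C^3}$. The same expansion applies to the derivatives of $G$ with respect to $\eta$, and to $[G(\eta),\theta]$. By interpolation and (2.2), the functions $F(u)$, $B$, $V$ and $a-g$ are smooth tame functions of $u$, with components in $\mathcal S(I)$.

We next linearize. The shape derivative formula [15] is
$$
DG(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\operatorname{div}(V\zeta). \tag{2.5}
$$
The variation of $\frac12|\nabla\psi|^2-\frac12(1+|\nabla\eta|^2)B^2$ is $V\cdot\nabla\delta\psi-BV\cdot\nabla\delta\eta-B\,\delta(G(\eta)\psi)$. Set $M_u(f_1,f_2)=(f_1,f_2-Bf_1)$. Then, for every $u$,
$$
\partial_t-DF(u)=M_u^{-1}(\partial_t-\mathcal A_u)M_u,\qquad
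\mathcal A_u\binom{\zeta}{\varphi}=\binom{G(\eta)\varphi-\operatorname{div}(V\zeta)}{-V\cdot\nabla\varphi-a\zeta}. \tag{2.6}
$$
Both $M_u$ and $M_u^{-1}$ are smooth tame families, so it suffices to study $\partial_t-\mathcal A_u$.

**Lemma 2.2.** *The equation $U_t=\mathcal A_uU$ has a propagator $S_u(t,t')$ on $X$. Uniformly in $t,t'\in I$,*
$$
\|S_u(t,t')U\|_0\le C\|U\|_0,\qquad \|S_u(t,t')U\|_n\le C_n\big(\|U\|_n+|u|_{n+r}\|U\|_1\big)\quad(n\ge1). \tag{2.7}
$$
*If $I$ is bounded, the same holds without the condition on the mean of the first component. Moreover, the following maps have smooth tame families of inverses:*

*(i) $U\mapsto(U_t-\mathcal A_uU,\,U(t_0))$, from $\mathcal X(I)$ to $\mathcal X(I)\times X$, if $I$ is bounded and $t_0\in I$;*

*(ii) $U\mapsto U_t-\mathcal A_uU$, from $\mathcal X(I)$ to itself, if $I=[0,\infty)$.*

**Proof.** For $U=(\zeta,\varphi)$ let $\mathcal E(U)=(a\zeta,\zeta)+(G\varphi,\varphi)+\mu(\varphi)^2$, which is equivalent to $\|U\|_0^2$. For a solution, the terms $(a\zeta,G\varphi)$ cancel in the derivative of $\mathcal E$, and
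$$
\begin{aligned}
\frac{d\mathcal E}{dt}={}&\big((a_t+V\cdot\nabla a-a\operatorname{div}V)\zeta,\zeta\big)+(DG[\eta_t]\varphi,\varphi)\\
&-2(G\varphi,V\cdot\nabla\varphi)-2\mu(\varphi)\,\mu(V\cdot\nabla\varphi+a\zeta).
\end{aligned}
$$
If $\mu(\zeta)=0$, we may replace $a$ by $a-g$ in the last term. Lemma 2.1 and (2.2) then give $|d\mathcal E/dt|\le C(1+t)^{-2}\mathcal E$. On a bounded interval the condition $\mu(\zeta)=0$ is not needed.

For $1\le|\alpha|\le n$, formula (2.4), the Leibniz rule and interpolation give
$$
\|[\partial_x^\alpha,\mathcal A_u]U\|_0\le C_n(1+t)^{-2}\big(\|U\|_n+|u|_{n+r}\|U\|_1\big).
$$
We apply Gronwall's lemma to $\sum_{|\alpha|\le n}\mathcal E(\partial_x^\alpha U)$, first for $n=1$ and then for all $n$. This proves (2.7) as an a priori estimate.

For existence, add $\epsilon\Delta U$ to the right-hand side, or $-\epsilon\Delta U$ for the backward problem. The resulting system is parabolic. The new term contributes at most $-c\epsilon\|\nabla U\|_0^2+C\epsilon\|U\|_0\|\nabla U\|_0\le C\epsilon\mathcal E$ to the energy inequality. We may therefore let $\epsilon\to0$ on each bounded interval.

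The inverse in (i) is given by Duhamel's formula. In (ii) it is
$$
U(t)=-\int_t^\infty S_u(t,t')f(t')\,dt', \tag{2.8}
$$
and this is the only decaying solution, by (2.7). The tame estimates for the $x$-derivatives and for the weighted supremum follow from (2.7) and (2.2). Those for the $t$-derivatives follow from the equation, by induction and interpolation. We conclude by (H1). ∎

Lemma 2.2 and (H2) give the following statement.

**Lemma 2.3.** *(i) Let $(\bar u,\bar P)$ be a trajectory on $I=[0,T]$. For $(u_0,P)$ near $(\bar u(0),\bar P)$ in $X\times\mathcal S(I)$, the system (1.1) has a solution near $\bar u$ with $u(0)=u_0$, depending smoothly on $(u_0,P)$.*

*(ii) The map $u\mapsto u_t-F(u)$ is a diffeomorphism between two open neighbourhoods of $0$ in $\mathcal X([0,\infty))$.*

The next lemma will be used twice to correct an approximate right inverse.

**Lemma 2.4.** *Let $K_u:X\to X$ be a smooth tame family of linear maps. Suppose that $1+K_u$ extends to an isomorphism of $X^1$ with uniformly bounded inverse. Suppose also that, for all $n\ge2$ and $\epsilon>0$,*
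$$
\|K_uf\|_n\le\epsilon\|f\|_n+C_{n,\epsilon}(1+|u|_{n+r})\|f\|_1. \tag{2.9}
$$
*Then $(1+K_u)^{-1}$ is a smooth tame family on $X$.*

**Proof.** By (2.9), $K_u$ is compact on $X^n$ for $n\geq2$. The operator $1+K_u$ is injective on $X^n$, hence invertible there. Taking $\epsilon=\frac12$, we obtain
$$
\|(1+K_u)^{-1}f\|_n\le2\|f\|_n+C_n(1+|u|_{n+r})\|f\|_1 .
$$
Now apply (H1). ∎

We turn to the equation at rest, and use complex scalars. Write $G_0=G(0)$ and $S_0(t)=e^{t\mathcal A_0}$. For $k\in\mathbb Z^d$ let $\lambda_k=|k|\tanh(h|k|)$, or $\lambda_k=|k|$ if $h=\infty$. Set
$$
\Omega_k=\sqrt{g\lambda_k},\qquad e_k^\pm=(\pm i\Omega_k/g,\,1)\,e^{ik\cdot x}.
$$
Then $S_0(t)e_k^\pm=e^{\mp i\Omega_kt}e_k^\pm$ and $(0,e^{ik\cdot x})=\frac12(e_k^++e_k^-)$. If $e_0^+=e_0^-$ is counted once, these vectors form an orthogonal basis of $X^n$ for an equivalent norm, and $\|e_k^\pm\|_n$ is comparable to $\langle k\rangle^{n+1/2}$.

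If $|l|\neq|k|$, then $\big||l|-|k|\big|\ge(2|k|+1)^{-1}$. The derivative of $\Omega_k$ with respect to $|k|$ is at least $c\langle k\rangle^{-1/2}$. Hence
$$
|\Omega_k\pm\Omega_l|\ge c\langle k\rangle^{-3/2}\quad\text{whenever }\Omega_k\pm\Omega_l\ne0. \tag{2.10}
$$

Fix $\chi_0\in C_c^\infty(\omega)$ with $\chi_0\ge0$ and $\chi_0\not\equiv0$. There is $c>0$ such that $\int\chi_0|q|^2\ge c\int|q|^2$ for every eigenfunction $q$ of the Laplacian on $\mathbb T^d$. This is elementary for $d=1$. In general it is due to Connes [8], and it is also a special case of the observability of the Schrödinger equation on $\mathbb T^d$ from any open set [5]. Inverting the Gram matrix on each eigenspace, we obtain functions $q_k$ with
$$
-\Delta q_k=|k|^2q_k,\qquad\|q_k\|_{L^2}\le C,\qquad\widehat{\chi_0q_k}(l)=\delta_{kl}\ \text{ for }|l|=|k|. \tag{2.11}
$$

**Proof of Theorem 1.1.** Let $I=[0,\infty)$. Let $\chi(t,x)$ be the product of $\chi_0(x)$ and a smooth function of $t$ which vanishes near $0$ and equals $1$ for $t\ge1$. Part (i) will follow from (H3), applied at $(0,0)$ to
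$$
\Phi(u,p)=\big(u_t-F(u)-(0,\chi p),\ u(0)\big),\qquad (u,p)\in\mathcal X(I)\times\mathcal S(I).
$$
By (2.6) and (2.8), it is enough to find a smooth tame family of right inverses of
$$
\Lambda_up=\int_0^\infty S_u(0,t)(0,\chi p(t))\,dt,\qquad\Lambda_u:\mathcal S(I)\to X .
$$

*Step 1. Comparison with the equation at rest.* Let $m=d+2$. By (2.2) and (2.4),
$$
\|(\mathcal A_u(t)-\mathcal A_0)U\|_n\le C_n(1+t)^{-m-1}\big(|u|_r\|U\|_{n+1}+|u|_{n+r}\|U\|_1\big).
$$
Consequently the strong limits
$$
W_u=\lim_{t\to\infty}S_u(0,t)S_0(t),\qquad W_u^{-1}=\lim_{t\to\infty}S_0(-t)S_u(t,0)
$$
exist on $X$, satisfy the bounds (2.7), and are inverse to each other. We have
$$
W_uf=f+\int_0^\infty S_u(0,t)(\mathcal A_0-\mathcal A_u(t))S_0(t)f\,dt .
$$
Thus $W_u$ is a smooth tame family by Lemma 2.2(ii), and so is $W_u^{-1}$ by (H1). Moreover,
$$
W_u^{-1}S_u(0,t)-S_0(-t)=\int_t^\infty S_0(-t')(\mathcal A_u(t')-\mathcal A_0)S_u(t',t)\,dt',
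$$
which gives
$$
\|(W_u^{-1}S_u(0,t)-S_0(-t))U\|_n\le C_n(1+t)^{-m}\big(|u|_r\|U\|_{n+1}+|u|_{n+r}\|U\|_1\big). \tag{2.12}
$$

*Step 2. An approximate right inverse.* We control the frequency $k$ at times of order $\langle k\rangle^2$, where the decay in (2.12) outweighs the loss of a derivative. Fix a real function $\beta\in C_c^\infty(1,2)$ with $\int\beta=1$. For $L_0\ge1$ set $T_k=L_0\langle k\rangle^2$, and define a linear map $\mathcal R$ by
$$
\mathcal Re_k^\pm=c_kT_k^{-1}\beta(t/T_k)\,e^{\mp i\Omega_kt}q_k(x),\qquad c_0=1,\quad c_k=2\ \ (k\ne0).
$$
We have $|\mathcal Re_k^\pm|_n\le C_{n,L_0}\langle k\rangle^{n+d}$, so $\mathcal R:X\to\mathcal S(I)$ is tame. This is the reason for the exponent $n/2$ in (2.1).

With $\hat\beta(\xi)=\int\beta(s)e^{-is\xi}ds$, we compute
$$
\Lambda_0\mathcal Re_k^+=\frac{c_k}2\sum_l\widehat{\chi_0q_k}(l)\Big[\hat\beta\big(T_k(\Omega_k-\Omega_l)\big)e_l^++\hat\beta\big(T_k(\Omega_k+\Omega_l)\big)e_l^-\Big],
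$$
and similarly for $e_k^-$. By (2.11), the terms in which the argument of $\hat\beta$ vanishes add up to $e_k^+$. In the other terms that argument has modulus at least $cL_0\langle k\rangle^{1/2}$, by (2.10). Since $\hat\beta$ decays rapidly,
$$
\|\Lambda_0\mathcal Re_k^\pm-e_k^\pm\|_n\le C_nL_0^{-1}\langle k\rangle^{n+1/2-2m}.
$$
Since $\mathcal Re_k^\pm$ is supported in $t\ge\langle k\rangle^2$, the estimate (2.12) gives
$$
\|(W_u^{-1}\Lambda_u-\Lambda_0)\mathcal Re_k^\pm\|_n\le C_n\langle k\rangle^{-2m}\big(|u|_r\langle k\rangle^{n+3/2}+|u|_{n+r}\langle k\rangle^{3/2}\big).
$$

Define $K_u$ by $W_u^{-1}\Lambda_u\mathcal R=1+K_u$. The coefficients of $f$ in the basis $(e_k^\pm)$ are bounded by $C_j\langle k\rangle^{-j-1/2}\|f\|_j$ for every $j$. Summing over $k$, we obtain
$$
\|K_uf\|_n\le C_n(L_0^{-1}+|u|_r)\|f\|_{n-1}+C_n|u|_{n+r}\|f\|_0\qquad(n\ge1),
$$
with $C_n$ independent of $L_0$. For real $f$ we replace $\mathcal Rf$ by its real part. This preserves the estimate, because $\Lambda_u$ and $W_u$ are real operators.

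Fix $L_0$ large and then shrink the ball of the Convention, so that $\|K_u\|_{\mathcal L(X^1)}\le\frac12$. Condition (2.9) follows by interpolation. By Lemma 2.4, $\mathcal R(1+K_u)^{-1}W_u^{-1}$ is a smooth tame family of right inverses of $\Lambda_u$. This proves (i).

*Step 3. Proof of (ii).* Shrink $\mathcal V_0$ so that, for $(u,P)=\mathcal T(u_0)$, the function $u$ lies in the domain of the diffeomorphism of Lemma 2.3(ii). Let $\varrho$ be smooth, with $\varrho=1$ for $t\le\frac13$ and $\varrho=0$ for $t\ge\frac23$. Then $P_j=\varrho(t-j)P$ tends to $P$ in $\mathcal S(I)$. For large $j$, Lemma 2.3(ii) gives a solution $u_j\in\mathcal X(I)$ with control $P_j$, and $u_j\to u$.

For $t\ge j+1$ the energy $\frac12\int(g\eta_j^2+\psi_jG(\eta_j)\psi_j)$ is conserved. It tends to zero, so it vanishes. Hence $\eta_j=0$ and $\nabla\psi_j=0$ for $t\ge j+1$. The equation then gives $\partial_t\psi_j=0$, and the decay gives $\psi_j=0$. ∎

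## 3. Local exact controllability; sweeping trajectories

Let $(\bar u,\bar P)$ be a sweeping trajectory on $I=[0,T]$, and let $Q=(0,T)\times\omega$. In this section
$$
\Lambda_uP=\int_0^TS_u(T,t)(0,P(t))\,dt .
$$
On a bounded time interval, short waves move with the particles to leading order. We can therefore switch them on by a cutoff which is constant along particle paths outside $Q$.

By compactness there is $\chi_1\in C_c^\infty(Q)$, $\chi_1\ge0$, whose integral along every particle path of $\bar u$ is positive. The same then holds for $u$ near $\bar u$. Put $D_t=\partial_t+V\cdot\nabla$ and solve the transport equations
$$
D_t\theta_1=\chi_1,\quad\theta_1(0)=0;\qquad D_t\theta_2=0,\quad\theta_2(T)=\theta_1(T).
$$
Then $\theta_2>0$. As in Lemma 2.2, the function $\theta=\theta_1/\theta_2$ is a smooth tame function of $u$. It satisfies
$$
\theta=0\ \text{ near }t=0,\qquad\theta=1\ \text{ near }t=T,\qquad D_t\theta=\chi_1/\theta_2 .
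$$
For $f\in X$, let $(\zeta,\varphi)(t)=S_u(t,T)f$ and define the smooth control
$$
\mathcal R_uf=2(D_t\theta)\,\varphi. \tag{3.1}
$$
It is supported in $\operatorname{supp}\chi_1$.

**Lemma 3.1.** *The family $K_u=\Lambda_u\mathcal R_u-1$ is smooth tame and satisfies (2.9). Each $K_u$ is compact on $X^1$, and $u\mapsto K_u$ is continuous in the norm of $\mathcal L(X^1)$.*

**Proof.** The family is smooth tame by Lemma 2.2. Let $b=(D_t\theta)/a$ and
$$
\zeta^\theta=\theta\zeta+b\varphi,\qquad\varphi^\theta=\theta\varphi .
$$
This pair vanishes at $t=0$ and equals $f$ at $t=T$. Using $D_t\varphi=-a\zeta$ and $\zeta_t+\operatorname{div}(V\zeta)=G\varphi$, we find
$$
D_t\varphi^\theta+a\zeta^\theta=2(D_t\theta)\varphi,
$$
$$
\zeta^\theta_t+\operatorname{div}(V\zeta^\theta)-G\varphi^\theta=\big(b_t+\operatorname{div}(bV)\big)\varphi-[G,\theta]\varphi=:\mathcal Q\varphi .
$$
In the second identity the terms $(D_t\theta)\zeta$ and $bD_t\varphi$ have cancelled. Duhamel's formula now gives
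$$
K_uf=-\int_0^TS_u(T,t)(\mathcal Q\varphi(t),0)\,dt. \tag{3.2}
$$
The source in (3.2) need not have mean zero. Lemma 2.2 allows this on a bounded interval.

By Lemma 2.1(ii) and the analogue of (2.4), the operator $\mathcal Q$ has order zero:
$$
\|\mathcal Q\varphi\|_{H^n}\le C_n\big(\|\varphi\|_{H^n}+(1+|u|_{n+r})\|\varphi\|_{L^2}\big).
$$
On the other hand, (2.7) controls $\varphi$ in $H^{n+1/2}$, and
$$
\|\varphi\|_{H^n}\le\epsilon\|\varphi\|_{H^{n+1/2}}+C_{n,\epsilon}\|\varphi\|_{L^2}.
$$
Inserting these bounds in (3.2) gives (2.9). For $n=1$ it gives, uniformly in $u$,
$$
\|K_uf\|_1\le\epsilon\|f\|_1+C_\epsilon\|f\|_0 .
$$
Let $\Pi_j$ be the projection on the frequencies $|k|\le j$. The last inequality shows that $K_u\Pi_j\to K_u$ in $\mathcal L(X^1)$, uniformly in $u$. Each $K_u\Pi_j$ has finite rank and is continuous in $u$. The remaining assertions follow. ∎

It remains to remove a defect of finite dimension.

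**Lemma 3.2.** *In both cases of Theorem 1.2, $\Lambda_{\bar u}(C_c^\infty(Q))$ is dense in $X^1$.*

**Proof.** Since $S_{\bar u}(T,0)$ is an isomorphism of $X^1$, we have to show that a functional $\ell\in(X^1)'$ vanishes if
$$
\ell\big(S_{\bar u}(0,t)(0,f)\big)=0\qquad\text{for all }t\in[0,T],\ f\in C_c^\infty(\omega). \tag{3.3}
$$
We represent $\ell$ by a pair of distributions $(\ell_1,\ell_2)$, where $\ell_1$ is defined up to a constant.

*Case (a).* The control vanishes near $t=0$, so $\bar u=0$ there, by conservation of energy. Differentiating (3.3) at $t=0$ gives $\ell(\mathcal A_0^j(0,f))=0$ for all $j$. For $j=0,1,2,3$ this says that
$$
\ell_2,\quad G_0\ell_1,\quad G_0\ell_2,\quad G_0^2\ell_1\qquad\text{vanish in }\omega .
$$
If a distribution $v$ and $G_0v$ both vanish in an open set, then $v=0$. Indeed, after mollification, the harmonic extension of $v$ has zero Cauchy data on an open part of the surface. Thus $\ell_2=0$ and $G_0\ell_1=0$. So $\ell_1$ is constant, and $\ell=0$ on $X$.

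*Case (b).* We enlarge $\chi_1$ so that it is positive on a segment $[t_1,t_1+2\pi/|c|]\times\{x_1\}\subset Q$. We work in the coordinates $(t,x')$, where $x'=x-ct$. There the linearized equation is autonomous. It defines a group $\Sigma(t)$ with generator $\mathcal A_{\bar u}(0)+c\partial_x$. To each $\ell\in(X^1)'$ we associate the distribution
$$
\mathcal D_\ell(P)=\int_{\mathbb R}\ell\big(\Sigma(-t)(0,P(t))\big)\,dt\qquad\text{on }\mathbb R\times\mathbb T .
$$
Replacing $\ell$ by $\ell\circ\Sigma(s)$ translates $\mathcal D_\ell$ in time by $s$.

For small $\nu>0$, let $Q_\nu$ be the open $\nu$-neighbourhood of $\operatorname{supp}\chi_1$ in these coordinates. Let $\mathcal N_\nu$ be the space of those $\ell$ for which $\mathcal D_\ell=0$ in $Q_\nu$. A functional satisfying (3.3) belongs to $\mathcal N_\nu$. Every element of $\mathcal N_\nu$ annihilates the range of $S_{\bar u}(0,T)(1+K_{\bar u})$, so $\mathcal N_\nu$ has finite dimension by Lemma 3.1.

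The spaces $\mathcal N_\nu$ decrease as $\nu$ increases. Hence there are $\nu<\nu'$ with $\mathcal N_\nu=\mathcal N_{\nu'}$. This space is invariant under $\ell\mapsto\ell\circ\Sigma(s)$ for $|s|<\nu'-\nu$, and therefore for all $s$. For $\ell$ in it, $\mathcal D_\ell$ vanishes on all time translates of $Q_\nu$. By the choice of $\chi_1$, these translates cover $\mathbb R\times\mathbb T$.

Thus $\ell(\Sigma(-t)(0,f))=0$ for all $t$ and all $f\in C^\infty(\mathbb T)$. At $t=0$ this gives $\ell_2=0$. The derivative at $t=0$ then gives $\ell_1(G(\bar\eta(0))f)=0$. By the solvability of the Neumann problem, $G(\bar\eta(0))f$ ranges over all smooth functions of mean zero. Hence $\ell=0$. ∎

**Proof of Theorem 1.2.** By Lemma 3.1, $1+K_{\bar u}$ is a Fredholm operator of index zero on $X^1$. Let $j$ be the dimension of its kernel. By Lemma 3.2 there are $P_1,\dots,P_j\in C_c^\infty(Q)$ such that the vectors $\Lambda_{\bar u}P_i$ span a complement of its range. Choose $\ell^1,\dots,\ell^j\in(X^1)'$ whose restrictions to the kernel are linearly independent, and set
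$$
\mathcal R'_uf=\mathcal R_uf+\sum_{i=1}^j\ell^i(f)P_i,\qquad 1+K'_u=\Lambda_u\mathcal R'_u .
$$
The operator $1+K'_{\bar u}$ is injective and has index zero, so it is invertible on $X^1$. By norm continuity, $1+K'_u$ has a uniformly bounded inverse for $u$ near $\bar u$. The family $K'_u$ still satisfies (2.9). By Lemma 2.4, $\mathcal R'_u(1+K'_u)^{-1}$ is a smooth tame family of right inverses of $\Lambda_u$.

Let $\chi\in C_c^\infty(Q)$ equal $1$ on the supports of $\chi_1,P_1,\dots,P_j$. Consider
$$
\Phi(u,p)=\big(u_t-F(u)-(0,\bar P+\chi p),\ u(0),\ u(T)\big)\in\mathcal X(I)\times X\times X .
$$
By (2.6), finding a right inverse of $D\Phi(u,p)$ amounts to solving
$$
U_t=\mathcal A_uU+f+(0,\chi p'),\qquad U(0)=U_0,\qquad U(T)=U_1 .
$$
We take
$$
p'=\mathcal R'_u(1+K'_u)^{-1}\Big(U_1-S_u(T,0)U_0-\int_0^TS_u(T,t)f(t)\,dt\Big),
$$
so that $\chi p'=p'$, and we let $U$ be the solution of the Cauchy problem. This is a smooth tame family of right inverses.

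By (H3), $\Phi$ has a smooth tame right inverse near $(0,\bar u(0),\bar u(T))$ which sends this point to $(\bar u,0)$. Its value at $(0,u_0,u_1)$ is the required trajectory. ∎

## 4. Local exact controllability; the state of rest

We first construct a small wave which displaces all surface particles by nearly the same vector and then dies out. The flow (1.3) is lifted to $\mathbb R^d$.

**Lemma 4.1.** *Let $k\in\mathbb Z^d\setminus\{0\}$, $N\in\mathbb N$ and $\varepsilon_0,\delta_1>0$. There are $\sigma\in(0,\delta_1)$ and an open neighbourhood $\mathcal V\subset\mathcal V_0$ of $0$ with the following property. For every $u_0\in\mathcal V$ we have $\|\mathcal T(u_0)\|_{C^N}<\varepsilon_0$, and there is a trajectory $(u,P)$ on some interval $[0,T']$ such that*
$$
u(0)=u_0,\qquad u(T')\in\mathcal V,\qquad\|(u,P)\|_{C^N}<\varepsilon_0,\qquad\sup_x|\Theta(T',x)-x-\sigma k|<\delta_1\sigma .
$$

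**Proof.** *Step 1. An identity for the displacement.* Let $Z=\nabla G_0^{-1}\eta$. For any solution of (1.1),
$$
\frac d{dt}\big(\Theta-Z(t,\Theta)\big)=\mathcal M(u)(t,\Theta),\qquad\mathcal M(u)=V-\nabla G_0^{-1}G(\eta)\psi-(V\cdot\nabla)Z. \tag{4.1}
$$
The map $\mathcal M$ is smooth from a neighbourhood of $0$ in $\mathcal X([0,\infty))$ to $\mathcal S([0,\infty))^d$. Its linear part vanishes. By (1.2) and (2.5), its quadratic part is
$$
\mathcal M_2(u)=\eta\nabla G_0\psi+\nabla G_0^{-1}\operatorname{div}(\eta\nabla\psi)-(\nabla\psi\cdot\nabla)\nabla G_0^{-1}\eta .
$$
Consider the linear progressive wave
$$
v=\operatorname{Re}\big(e^{-i\Omega_kt}e_k^+\big)=\Big(-\frac{\Omega_k}g\sin\vartheta,\ \cos\vartheta\Big),\qquad\vartheta=k\cdot x-\Omega_kt .
$$
The first and third terms of $\mathcal M_2(v)$ add up to $\frac{\Omega_k}g\big(\lambda_k+\frac{|k|^2}{\lambda_k}\big)k\sin^2\vartheta$. The second term is a multiple of $k\cos2\vartheta$. Therefore
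$$
\mathcal M_2(v)=\kappa k+\kappa'k\cos2\vartheta,\qquad\kappa=\frac{\Omega_k}{2g}\Big(\lambda_k+\frac{|k|^2}{\lambda_k}\Big)>0, \tag{4.2}
$$
for some constant $\kappa'$. The vector $\kappa k$ is the Stokes drift.

*Step 2. Generation of the wave.* Let $\beta$ be as in Section 2. For large $L$ put
$$
P^{(1)}=2L^{-1}\beta'(t/L)\,\chi_0\operatorname{Re}\big(e^{-i\Omega_kt}q_k\big),\qquad0\le t\le3L .
$$
Let $u^{(1)}$ solve the equation linearized at rest, with this control and zero initial state. By (2.11), the resonant part of $u^{(1)}$ is $\beta(t/L)v$. In the other modes we integrate once by parts in Duhamel's formula, using (2.10) with $k$ fixed. This gives
$$
u^{(1)}=\beta(t/L)\,v+O(1/L) \tag{4.3}
$$
in every norm $\|\cdot\|_n$, uniformly on $[0,3L]$. In particular, $u^{(1)}(3L)=O(1/L)$.

For small $\varepsilon\in\mathbb R$ and $u_0\in X$, start (1.1) from $u_0$, apply the control $\varepsilon P^{(1)}$ on $[0,3L]$, and continue by $\mathcal T(u(3L))$. By Lemma 2.3(i) and Theorem 1.1, this defines a decaying trajectory $u^{\varepsilon,u_0}$. It depends smoothly on $(\varepsilon,u_0)$ and vanishes at $(0,0)$. Thus
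$$
u^{\varepsilon,0}=\varepsilon u^{(1)}+O_L(\varepsilon^2)\qquad\text{in }\mathcal X([0,\infty)).
$$
Here $u^{(1)}$ is continued for $t\ge3L$ by the state component of $D\mathcal T(0)u^{(1)}(3L)$. As a function of $t-3L$, this continuation is $O(1/L)$ in every norm (2.1).

Integrate (4.1) over $[0,\infty)$ for $u^{\varepsilon,0}$. The function $Z$ vanishes at both ends, and $\Theta(t,x)=x+O_L(\varepsilon)$. Hence, uniformly in $x$,
$$
\Theta(\infty,x)-x=\varepsilon^2\int_0^\infty\mathcal M_2(u^{(1)})(t,x)\,dt+O_L(\varepsilon^3).
$$
By (4.2) and (4.3), the integral equals $\kappa L\|\beta\|_{L^2}^2k+O(1)$ as $L\to\infty$.

Put $\sigma=\kappa L\|\beta\|_{L^2}^2\varepsilon^2$. Choose first $L$ large and then $\varepsilon>0$ small. We obtain $\sigma<\delta_1$, a trajectory of $C^N$ norm less than $\varepsilon_0$, and
$$
\sup_x|\Theta(\infty,x)-x-\sigma k|<\delta_1\sigma .
$$
By continuity, the same strict inequalities hold for $u^{\varepsilon,u_0}$ when $u_0$ lies in a small open neighbourhood $\mathcal V$ of $0$. We also take $\mathcal V$ so small that $\|\mathcal T(u_0)\|_{C^N}<\varepsilon_0$ on $\mathcal V$.

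*Step 3. Stopping in finite time.* Fix $u_0\in\mathcal V$. Follow $u^{\varepsilon,u_0}$ up to a large time $j$. On $[j,j+1]$, replace its control $P$ by $\varrho(t-j)P$, with $\varrho$ as in Section 2. The state at time $j$ and this control tend to $0$ as $j\to\infty$. By Lemma 2.3(i), applied at rest, the solution exists on $[j,j+1]$ and tends to $0$ with all its derivatives. For large $j$, the time $T'=j+1$ has the required properties. ∎

**Proof of Theorem 1.3.** *Step 1. A sweeping trajectory starting from rest.* The set $\omega$ contains a ball of centre $x_0$ and radius $2\delta_0$. Take $k=(1,j,\dots,j^{d-1})$ with $j$ so large that the closed curve $\{\tau k:0\le\tau\le2\pi\}$ is $\delta_0$-dense in $\mathbb T^d$. Choose $\delta_1$ with $(2\pi+|k|)\delta_1<\delta_0$, and apply Lemma 4.1.

Starting from rest, concatenate more than $2\pi/\sigma$ of the trajectories given by the lemma. The result is a trajectory of $C^N$ norm less than $\varepsilon_0$ which steers $0$ to a state $u^\sharp\in\mathcal V$.

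This trajectory is sweeping. Indeed, given $x$, choose $\tau\in[0,2\pi]$ such that $x+\tau k$ is within $\delta_0$ of $x_0$. After $\lfloor\tau/\sigma\rfloor$ of the pieces, the particle issued from $x$ is within $2\pi\delta_1+\sigma|k|<\delta_0$ of $x+\tau k$. It is then in $\omega$.

*Step 2. Exact return to rest.* By Theorem 1.2(a), every state in some neighbourhood $\mathcal U^\sharp$ of $u^\sharp$ is reached from rest by a trajectory close to that of Step 1. We take $\mathcal U^\sharp$ so small that these trajectories are sweeping and have $C^N$ norm less than $\varepsilon_0$.

By Theorem 1.1(ii), $\mathcal U^\sharp$ contains a state which is steered to rest in finite time, again with $C^N$ norm less than $\varepsilon_0$. Concatenation gives a sweeping trajectory on some interval $[0,T_1]$ which starts and ends at rest and has $C^N$ norm less than $\varepsilon_0$.

*Step 3. Conclusion.* Apply Theorem 1.2(a) to this loop. Every neighbourhood of $0$ in $X$ contains a set $\{u\in X:\|u\|_s<\delta\}$. Hence, for suitable $s$ and $\delta$, any two states of this set are joined in time $T_1$ by a trajectory of $C^N$ norm less than $\varepsilon_0$.

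Let $T_0=2T_1$ and $T\ge T_0$. Steer $u_0$ to rest, wait for a time $T-T_0$, and then steer the state of rest to $u_1$. ∎

**Remark 4.1.** The right inverse given by (H3) is tame. After adjusting $s$ and $\delta$, the trajectories of Theorem 1.3 therefore satisfy
$$
\|(u,P)\|_{C^n}\le C_n\big(1+\|u_0\|_{n+r}+\|u_1\|_{n+r}\big)
$$
for a fixed $r$ and all large $n$. By approximation and the Arzelà–Ascoli theorem, any two states of $X^{n+r}$ with $\|u_i\|_s<\delta$ are joined by a solution and a control of class $C^{n-1}$.

## 5. Global exact controllability; travelling waves

We first check the geometrical condition for travelling waves of arbitrary amplitude. Both parts of the next lemma are classical: see Wu [22] and Lannes [15] for the sign of $a$, and Ursell [20] for the drift.

**Lemma 5.1.** *Let $d=1$. A nontrivial travelling wave satisfies $a>0$, and it is sweeping on $[0,T]$ for all large $T$.*

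**Proof.** The pressure in the fluid, $\Pi=-\phi_t-\frac12|\nabla_{x,y}\phi|^2-gy$, is superharmonic and vanishes on the surface. If $h<\infty$, then $\Pi_y=-g$ on the bottom. If $h=\infty$, then $\Pi\to+\infty$ as $y\to-\infty$. In both cases $\Pi$ attains its minimum on the surface. Hopf's lemma gives $a=-\Pi_y|_{y=\eta}>0$.

By reflection we may assume $c>0$. The first equation of (1.1) gives $B=(V-c)\eta_x$. Hence the stream function $\Psi$ of the relative flow, defined by $\Psi_y=\phi_x-c$ and $\Psi_x=-\phi_y$, is constant on the surface. It is harmonic and not constant. It is constant on the bottom if $h<\infty$, and it tends to $+\infty$ as $y\to-\infty$ if $h=\infty$. By Hopf's lemma, $V-c$ does not vanish.

Since $c-\psi_x=(c-V)(1+\eta_x^2)$ and $\psi$ is periodic,
$$
\int_0^{2\pi}(c-V)(1+\eta_x^2)\,dx=2\pi c .
$$
Thus $c-V>0$, and $\int(c-V)\,dx<2\pi c$ because $\eta_x\not\equiv0$. In the moving frame, every particle of the surface moves backwards by one wavelength in the time
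$$
\tau=\int_0^{2\pi}\frac{dx}{c-V}\ \ge\ \frac{(2\pi)^2}{\int(c-V)\,dx}\ >\ \frac{2\pi}c .
$$
In the fixed frame it advances by $c\tau-2\pi>0$ during each time $\tau$. For large $T$ every particle therefore goes around $\mathbb T$. ∎

**Proof of Theorem 1.4.** The system (1.1) is invariant under the addition of a constant to $\psi$. By repeated use of Theorem 1.3, any two states of the form $(0,\mathrm{const})$ can be joined. It follows that the set $\mathcal C_+$ of states reachable from rest and the set $\mathcal C_-$ of states which can be steered to rest are both invariant under the addition of constants to $\psi$. Put $\mathcal C=\mathcal C_+\cap\mathcal C_-$.

For each $w\in\mathcal W$ there are an open neighbourhood $\mathcal U_w$ of $w$ and a constant $\gamma_w$ such that
$$
u\ \text{ can be steered to }\ u'+(0,\gamma_w)\qquad\text{for all }u,u'\in\mathcal U_w. \tag{5.1}
$$
If $w$ is trivial, then $w=(0,\mathrm{const})$ and this is Theorem 1.3. Otherwise it follows from Lemma 5.1 and Theorem 1.2(b), with $T$ a large multiple of $2\pi/|c|$ and $\gamma_w=\gamma T$.

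By (5.1), each $\mathcal U_w$ is either contained in $\mathcal C$ or disjoint from it. Since $\mathcal W$ is connected and $0\in\mathcal W\cap\mathcal C$, the first alternative holds for every $w$. Take $\mathcal U=\bigcup_{w\in\mathcal W}\mathcal U_w$. Any two states of $\mathcal U$ are joined through the state of rest. ∎

It remains to justify the statement about the linear equation.

**Proof of Proposition 1.1.** Suppose that every $f\in X$ can be reached at time $T$. By the open mapping theorem for Fréchet spaces, there are $n$ and $C$ such that each $f$ is reached by a control with $\|P\|_{L^2((0,T)\times\mathbb T^d)}\le C\|f\|_n$.

The entries of $S_0(t)$ are Fourier multipliers. For $|t|\le T$ and $|\xi|\ge1$ their symbols $m$ satisfy $|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{(1-|\alpha|)/2}$. Their kernels are therefore smooth away from the diagonal, uniformly in $t$. If $f$ is supported in a fixed closed ball disjoint from $\overline\omega$, Duhamel's formula gives
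$$
\|f\|_{n+1}\le C\|P\|_{L^2}\le C'\|f\|_n .
$$
This is false for rapidly oscillating $f$. ∎
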